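\documentclass[11pt]{article}
\usepackage{amsmath, amsthm, amssymb, bm, fullpage, hyperref}

\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{claim}{Claim}
\newtheorem{obs}{Observation}
\newtheorem{conj}{Conjecture}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\vph}{\varphi}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\U}{\mathcal{U}}

\title{Equitable List Coloring with $\Delta+1$ Colors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every graph $G$ with $\Delta(G)<k$ is equitably $k$-choosable, and even strongly so. This proves a 2003 conjecture of Kostochka, Pelsmajer, and West.
\end{abstract}

A \emph{$k$-assignment} $L$ gives each vertex $v$ of a graph $G$ a list $L(v)$ of $k$ colors. An \emph{$L$-coloring} is a proper coloring in which each vertex gets a color from its list. If $G$ has $n$ vertices, then an $L$-coloring is \emph{equitable} if it uses no color more than $\lceil n/k\rceil$ times. We call $G$ \emph{equitably $k$-choosable} if it has an equitable $L$-coloring for every $k$-assignment $L$. In scheduling terms, the vertices are jobs, the edges are conflicts, and each job accepts only $k$ time slots. We want a schedule in which no slot is overloaded.

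When all lists are equal, the basic result is due to Hajnal and Szemer\'edi \cite{HS}.

\begin{thm}[Hajnal--Szemer\'edi]
\label{HS-thm}
If $\Delta(G)<k$, then $V(G)$ can be partitioned into $k$ independent sets, any two of which differ in size by at most 1.
\end{thm}

Kostochka, Pelsmajer, and West \cite{KPW} introduced equitable choosability and proposed that the same degree condition suffices for arbitrary lists.

\begin{conj}[Kostochka--Pelsmajer--West]
\label{KPW-conj}
If $\Delta(G)<k$, then $G$ is equitably $k$-choosable.
\end{conj}

They verified Conjecture~\ref{KPW-conj} when $k\ge n/2$, and for several classes of graphs, including forests. Pelsmajer \cite{Pelsmajer} and Wang and Lih \cite{Wang-Lih} settled the case $\Delta(G)\le3$. Kierstead and Kostochka \cite{KK-list} settled the case $\Delta(G)\le7$. For larger degrees they showed that lists of size about $\frac76\Delta(G)$ suffice, and that lists of size $\Delta(G)+2$ suffice when $n\ge\Delta(G)^3$. Kierstead, Kostochka, and Xiang \cite{KKX-planar} proved the conjecture for a class containing all planar graphs; their survey \cite{KKX-survey} covers the wider subject. Recently, Theorem~\ref{HS-thm} has been given a shorter proof \cite{DeBiasio}, extended to unequal class sizes \cite{Birken}, and adapted to classes that induce forests \cite{Gao-Shan,Niu-Zhang}. Each of these results concerns colorings without lists.

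We prove Conjecture~\ref{KPW-conj} in a stronger form, using a notion from \cite{KKX-planar,KKX-survey}. Write $n=k(m-1)+r$ with $1\le r\le k$, so that $m=\lceil n/k\rceil$. An $L$-coloring is \emph{strongly equitable} if every color class has size at most $m$ and at most $r$ classes have size exactly $m$.

\begin{mainthm}
If $\Delta(G)<k$ and $L$ is a $k$-assignment for $G$, then $G$ has a strongly equitable $L$-coloring. In particular, $G$ is equitably $k$-choosable.
\end{mainthm}

The complete graph $K_{k+1}$ shows that the degree bound is sharp. The only earlier result that our proof uses is Theorem~\ref{HS-thm}, and we use it only to dispose of the case that all lists are equal.

\section{Preliminaries}

All graphs are finite and simple. We write $N(v)$ for the neighborhood of $v$, and $N[v]:=N(v)\cup\{v\}$. For disjoint vertex sets $X$ and $Y$, we write $E(X,Y)$ for the set of edges with one end in each. Paths in digraphs are directed and may have length 0. We \emph{reach} one vertex of a digraph from another if some path leads from the second to the first.

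We begin with an inequality that we will apply to sums of weights.

\begin{lem}
\label{weight-lem}
Fix integers $s\ge1$ and $0\le e<p$. Let $q_1,\dots,q_s$ be positive numbers with sum at most $s(p-e)+2e$, and let $\sigma:=\sum_{i=1}^s1/q_i$.
\begin{enumerate}
\item[(a)] We have $\sigma\ge\frac sp+\frac{(s-2)e}{p^2}$.
\item[(b)] If $s+e\ge\frac{3p}2+4$, then $\sigma\ge\frac{s+e}p$.
\end{enumerate}
\end{lem}

\begin{proof}
The Cauchy--Schwarz inequality gives $\sigma\ge s^2/(sp-(s-2)e)$. Let $\xi:=\frac{(s-2)e}{sp}$, and note that $\xi<1$. Now $\sigma\ge\frac sp\cdot\frac1{1-\xi}\ge\frac sp(1+\xi)$, which is (a).

For (b), let $a:=s+e$ and $g:=a-p$. Since $g\ge4$ and $g-1\ge p/2$, we have $g(g-1)\ge2p$; equivalently, $g(g+1)\ge2a$. Also $s\ge g+1$, since $e\le p-1$. Thus
\[
s^2p-a\bigl(sp-(s-2)e\bigr)=e(sg-2a)\ge0,
\]
and so $\sigma\ge a/p$.
\end{proof}

Given $G$, $L$, $m$, and $r$ as above, a \emph{near-coloring} is an $L$-coloring of $G-x$, for some vertex $x$, in which every class has size at most $m$ and at most $r-1$ classes have size $m$. The next lemma lets us start the proof from a near-coloring.

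\begin{lem}
\label{start-lem}
Fix $k$, and let $(G,L)$ be a counterexample to the Main Theorem with as few vertices as possible. Then $m\ge2$, the lists are not all equal, and $G$ has a near-coloring.
\end{lem}

\begin{proof}
If $m=1$, then $n=r\le k$, and we can greedily give the vertices distinct colors. If all lists are equal, then Theorem~\ref{HS-thm} gives a strongly equitable $L$-coloring. Finally, fix a vertex $x$. By minimality, $G-x$ has a strongly equitable $L$-coloring. If $r\ge2$, then its classes have size at most $m$, and at most $r-1$ of them have size $m$. If $r=1$, then its classes have size at most $m-1$. In both cases it is a near-coloring of $G$.
\end{proof}

Our method builds on the one that Cranston and Mahmoud \cite{CM} used for 1-planar graphs, following Kostochka, Lin, and Xiang \cite{KLX}. It combines exchanges at solo vertices, shifts among inaccessible classes, a weighting argument, and a count of the edges leaving the accessible classes. The digraph below, the solo vertices, and the weights on solo edges go back to Kierstead and Kostochka \cite{KK-short}, who adapted the digraph to lists in \cite{KK-list}. The idea of working only with the classes that the surplus vertex can reach appears in \cite{KKMS}.

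\begin{definition}
\label{digraph-def}
Fix a near-coloring $\vph$. By a \emph{color} we mean an element of some list. Let $V_\alpha$ be the (possibly empty) class of color $\alpha$. We call $\alpha$ \emph{full} if $|V_\alpha|=m$, and \emph{light} otherwise. A vertex $v$, colored or not, is \emph{movable} to $\alpha$ if $\alpha\in L(v)$ and $N[v]\cap V_\alpha=\emptyset$. Let $\HH$ be the digraph on the colors that has an arc $\beta\alpha$ whenever some vertex of $V_\beta$ is movable to $\alpha$. Each such vertex is a \emph{witness} of the arc.

A color is \emph{accessible} if it reaches a light color in $\HH$, and its \emph{depth} is the length of a shortest path from it to a light color. So the light colors are exactly those of depth 0. Let $\A$ be the set of accessible colors, and let $\B$ be the set of all other colors. Let $b:=|\B|$ and $a:=k-b$. There may be more than $k$ colors, so $|\A|$ may exceed $a$.

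For each $i\ge0$, let $M_i$ be the set of vertices that are movable to some color of depth $i$ and that lie in no class of depth at most $i$. The colors of depth $i+1$ are exactly the colors used on $M_i$. The \emph{signature} of $\vph$ is the sequence $(|M_0|,|M_1|,\dots)$.
\end{definition}

\begin{obs}
\label{shift-obs}
To \emph{shift} along a path or cycle of $\HH$, we choose one witness of each arc and simultaneously recolor each witness with the head of its arc. The result is again an $L$-coloring, since each class gains at most one vertex, and that vertex had no neighbor in the class. Shifting along a cycle changes no class size. Shifting along a path of positive length decreases the size of its first class by 1, increases the size of its last class by 1, and changes no other size.

We say that we \emph{complete} $\vph$ if we find an $L$-coloring of all of $G$ with the same class sizes as $\vph$, except that one light class is larger by 1. Every such coloring is strongly equitable.
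\end{obs}

We now sketch the proof. In the usual proofs of Theorem~\ref{HS-thm}, we move a vertex from an inaccessible class to an accessible class, and then recolor the inaccessible classes by induction. With lists this fails, since the vertices in these classes may have fewer than $b$ colors of $\B$ in their lists. So we make exchanges only with the set $P$ of vertices that can be uncolored by shifting. The other inaccessible classes enter the proof only through a count of edges.

Each vertex $y\in P$ has a neighbor in every accessible class that its list allows. Some of these neighbors are \emph{solo}, that is, the only neighbor of $y$ in their class. By choosing the signature to be lexicographically maximum, we ensure that a typical solo vertex is solo for only a few vertices of $P$. (Lexicographic choices of this kind are familiar from work of Haxell \cite{Haxell}.) When $a$ is large, this forces the accessible classes to contain more vertices than they do.

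When $a$ is small, $y$ may have few solo neighbors, but then it sends extra edges to the accessible classes. These extra edges force many vertices there to be movable. So we show that both the movable vertices and the immovable solo vertices are numerous, and again the accessible classes are too small. The remaining obstacle is that a solo vertex might itself be movable. To handle this, we count not in $\A$ but in a carefully chosen subset $\U$ of $\A$.

\section{Proof}

\begin{proof}[Proof of the Main Theorem]
Fix $k$, and let $(G,L)$ be a counterexample with as few vertices as possible. By Lemma~\ref{start-lem}, near-colorings exist. Among those with the fewest full colors, choose $\vph$ with lexicographically maximum signature, and let $x$ be its uncolored vertex. We use the notation of Definition~\ref{digraph-def}, always with respect to $\vph$ unless we say otherwise.

We cannot complete $\vph$. In particular, $x$ is movable to no accessible color. Otherwise, we could shift along a path from that color to a light color, and then color $x$.

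\begin{claim}
\label{few-full}
At most $k-2$ colors are full.
\end{claim}

\begin{proof}[Proof of Claim~\ref{few-full}]
At most $r-1\le k-1$ colors are full, so assume that exactly $k-1$ are. Now $(k-1)m+1$ vertices lie outside the light classes, and each has a light color in its list. Since $n\le km$, the light classes contain at most $m-1$ vertices, and these have at most $(k-1)(m-1)$ neighbors. So some vertex $v$ outside the light classes is movable to a light color $\alpha$. As $v\ne x$, the class of $v$ is full. Moving $v$ to $\alpha$ cannot reduce the number of full colors, so $|V_\alpha|=m-1$. Hence every other light class is empty.

The lists are not all equal, so some list $L(v')$ contains a light color $\delta\ne\alpha$. Since $V_\delta=\emptyset$, the vertex $v'$ is movable to $\delta$, and so $v'\ne x$. If the class of $v'$ is full, then move $v'$ to $\delta$. Otherwise $v'\in V_\alpha$; in this case, move $v'$ to $\delta$ and move $v$ to $\alpha$. Since $m\ge2$, in each case we get a near-coloring with fewer full colors, a contradiction.
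\end{proof}

Since $x$ has fewer than $k$ neighbors, it is movable to some color. Let $\PP$ be the set of colors reached in $\HH$ from the colors to which $x$ is movable. Let $p:=|\PP|$ and $P:=\{x\}\cup\bigcup_{\alpha\in\PP}V_\alpha$. Note that $\PP\subseteq\B$. Thus $1\le p\le b$ and $|P|=pm+1$.

By the definition of $\PP$, no vertex of $P$ is movable to a color outside $\PP$. So, for each $y\in P$ and each color $\beta\notin\PP$, the \emph{excess}
\[
e(y,\beta):=\begin{cases}|N(y)\cap V_\beta|-1&\text{if }\beta\in L(y),\\ |N(y)\cap V_\beta|&\text{if }\beta\notin L(y)\end{cases}
\]
is nonnegative. Let $e(y):=\sum_{\beta\notin\PP}e(y,\beta)$.

\begin{claim}
\label{P-claim}
Each $y\in P$ satisfies the following.
\begin{enumerate}
\item[(a)] We have $|N[y]\cap P|\le p-e(y)$. In particular, $e(y)\le p-1$.
\item[(b)] Some near-coloring leaves $y$ uncolored, has the same class sizes as $\vph$, and has the same class as $\vph$ for each color outside $\PP$.
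\end{enumerate}
\end{claim}

\begin{proof}[Proof of Claim~\ref{P-claim}]
The number of neighbors of $y$ outside $P$ is $|L(y)\setminus\PP|+e(y)$, which is at least $k-p+e(y)$. Since $|N[y]|\le k$, this gives (a).

If $y=x$, then (b) is trivial. Otherwise, take a path in $\HH[\PP]$ from a color $\gamma$ to which $x$ is movable to the color of $y$. Shift along this path, color $x$ with $\gamma$, and uncolor $y$.
\end{proof}

When we \emph{release} $y$, we pass to the near-coloring in Claim~\ref{P-claim}(b). Doing this changes no accessible class, so it preserves all arcs between accessible colors, along with their witnesses.

Fix $y\in P$. A vertex $w$ is \emph{solo} for $y$ if $N(y)\cap V_\alpha=\{w\}$ for some $\alpha\in L(y)\cap\A$. Let $Q(w)$ be the set of vertices of $P$ for which $w$ is solo, and let $q(w):=|Q(w)|$. We first restrict where a solo vertex can move.

\begin{claim}
\label{solo-claim}
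Suppose that $w\in V_\alpha$ is solo for $y\in P$ and that $w$ is movable to $\gamma$.
\begin{enumerate}
\item[(a)] Every path from $\gamma$ to a light color contains $\alpha$.
\item[(b)] If $\gamma$ reaches $\beta$ in $\HH-\alpha$, then every vertex of $V_\beta$ that is movable to $\alpha$ is adjacent to $y$.
\end{enumerate}
\end{claim}

\begin{proof}[Proof of Claim~\ref{solo-claim}]
Assume that some path from $\gamma$ to a light color avoids $\alpha$. Release $y$, shift along this path, move $w$ to $\gamma$, and color $y$ with $\alpha$. This completes $\vph$, a contradiction. So (a) holds.

For (b), assume that $v\in V_\beta$ is movable to $\alpha$ and is not adjacent to $y$. A path from $\gamma$ to $\beta$ in $\HH-\alpha$ forms a cycle $C$ with the arcs $\alpha\gamma$ and $\beta\alpha$; we take $w$ and $v$ as the witnesses of these two arcs. All colors on $C$ are accessible. Let $S$ be a path from $\alpha$ to a light color. By (a), the path $S$ meets $C$ only in $\alpha$. Also by (a), applied to the second color of $S$, if $S$ has positive length, then $w$ is not a witness of its first arc.

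Release $y$ and shift along $C$. This replaces $w$ by $v$ in the class of $\alpha$, so $y$ now has no neighbor in that class. The witnesses of the arcs of $S$ are still witnesses. Shifting along $S$ and coloring $y$ with $\alpha$ completes $\vph$, a contradiction.
\end{proof}

The next claim is the only place where we use the signature.

\begin{claim}
\label{q-claim}
If $w_1,\dots,w_s$ are distinct vertices that are solo for $y\in P$, then
\[
\sum_{j=1}^sq(w_j)\le s\bigl(p-e(y)\bigr)+2e(y).
\]
\end{claim}

\begin{proof}[Proof of Claim~\ref{q-claim}]
For an accessible color $\alpha$ of depth $i$, let $T_\alpha$ be the set of vertices in $N(y)\cap M_i$ that are movable to $\alpha$ and to no other color of depth $i$. We first show that if $w\in V_\alpha$ is solo for $y$, then
\begin{equation}
\label{q-bound}
q(w)\le|N[y]\cap P|+|T_\alpha|.
\end{equation}

Release $y$, color $y$ with $\alpha$, and uncolor $w$. The resulting near-coloring $\psi$ has the same class sizes as $\vph$. It has the same class as $\vph$ for each color outside $\PP\cup\{\alpha\}$, and it agrees with $\vph$ on each vertex outside $P\cup\{w\}$.

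We show by induction that, for each $h\le i$, the colors of depth $h$ are the same for $\psi$ as for $\vph$. This is clear for $h=0$. Suppose that it holds up to some $h<i$. The classes of depth at most $h$ are then identical in the two colorings, so $M_h(\psi)=M_h(\vph)$. This set contains no vertex of $P$. By Claim~\ref{solo-claim}(a), it also does not contain $w$, since a shortest path from a color of depth $h$ to a light color avoids $\alpha$. So $\psi$ and $\vph$ agree on this set, and therefore have the same colors of depth $h+1$. This finishes the induction. It also shows that $M_h(\psi)=M_h(\vph)$ for all $h<i$. By our choice of $\vph$, we get $|M_i(\psi)|\le|M_i(\vph)|$.

Among the classes of depth at most $i$, the only change from $\vph$ to $\psi$ is that $y$ replaces $w$ in the class of $\alpha$. Thus $M_i(\psi)$ contains $M_i(\vph)\setminus T_\alpha$. It also contains $Q(w)\setminus N[y]$, since each vertex of this set is now movable to $\alpha$ and has a color in $\PP$. These two sets are disjoint, because $M_i(\vph)\cap P=\emptyset$. Hence $|Q(w)\setminus N[y]|\le|T_\alpha|$, which proves \eqref{q-bound}.

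Next we bound $\sum_{\alpha\in\A}|T_\alpha|$. Fix $v\in T_\alpha$, where $\alpha$ has depth $i$. The color $\beta$ of $v$ has depth $i+1$. So $v$ determines $i$, and hence $\alpha$; that is, the sets $T_\alpha$ are pairwise disjoint. A shortest path from $\alpha$ to a light color avoids $\beta$, so Claim~\ref{solo-claim}(a) shows that $v$ is not solo for $y$. Thus $e(y,\beta)\ge1$, which gives $|N(y)\cap V_\beta|\le e(y,\beta)+1\le2e(y,\beta)$. Summing over all such $\beta$ gives $\sum_{\alpha\in\A}|T_\alpha|\le2e(y)$.

The vertices $w_1,\dots,w_s$ have distinct colors. So the claim follows by summing \eqref{q-bound} and using Claim~\ref{P-claim}(a).
\end{proof}

Whenever $w$ is solo for $y$, we give the edge $wy$ weight $1/q(w)$. Thus each vertex in an accessible class is incident to total weight at most 1. By Claim~\ref{q-claim}, we can apply Lemma~\ref{weight-lem}, with $e=e(y)$, to any $s\ge1$ weighted edges at a vertex $y\in P$. We now consider two cases, according to the size of $a$.

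\medskip
\textbf{Case 1: $\bm{a\ge\frac{3p}{2}+4}$.}
Fix $y\in P$. Its list contains at least $k-b=a$ accessible colors, and $y$ has two or more neighbors in at most $e(y)$ of these classes. So at least $s:=a-e(y)$ vertices are solo for $y$, and $s\ge1$ by Claim~\ref{P-claim}(a). By Lemma~\ref{weight-lem}(b), the total weight at $y$ is at least $a/p$. Hence the total weight of all edges is at least $(pm+1)a/p>am$. But the accessible classes contain only $n-1-bm\le am-1$ vertices, a contradiction.

\medskip
\textbf{Case 2: $\bm{a<\frac{3p}{2}+4}$.}
For $\U\subseteq\A$, a \emph{leak} of $\U$ is a pair $(v,\alpha)$ such that $\alpha\in\U$, the vertex $v$ is movable to $\alpha$, and $v$ lies in no class of $\U$. Let $\ell(\U)$ be the number of leaks. Choose an inclusion-minimal set $\U\subseteq\A$ that contains every light color and satisfies
\begin{equation}
\label{leak-bound}
\ell(\U)\le2|\A\setminus\U|.
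\end{equation}
Such a set exists, since $\ell(\A)=0$.

Define $u$ so that exactly $k-u$ colors lie outside $\U$. All of these colors are full, so $u\ge2$ by Claim~\ref{few-full}. Every list contains at least $u$ colors of $\U$, and $|\A\setminus\U|=a-u$. Let $U:=\bigcup_{\alpha\in\U}V_\alpha$, and let $F$ be the set of vertices of $U$ that are movable to no color of $\U$. For each $y\in P$, let $e_\U(y):=\sum_{\beta\in\U}e(y,\beta)$. Note that $e_\U(y)\le e(y)\le p-1$.

\begin{claim}
\label{fixed-claim}
For each $y\in P$, at least $u-e_\U(y)$ vertices of $F$ are solo for $y$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{fixed-claim}]
Call a color $\alpha\in L(y)\cap\U$ \emph{crowded} if $y$ has at least two neighbors in $V_\alpha$. Call it \emph{loose} if $y$ has exactly one neighbor in $V_\alpha$ and this neighbor is not in $F$. For every other color of $L(y)\cap\U$, the class contains a vertex of $F$ that is solo for $y$. So it suffices to show that at most $e_\U(y)$ colors are crowded or loose.

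Let $\alpha$ be loose, and let $w$ be the neighbor of $y$ in $V_\alpha$. Choose $\gamma\in\U$ to which $w$ is movable, and let $\R_\alpha$ be the set of colors that $\gamma$ reaches in $\HH[\U]-\alpha$. This set contains $\gamma$. By Claim~\ref{solo-claim}(a), it contains no light color. Every arc from $\R_\alpha$ to $\U\setminus\R_\alpha$ ends at $\alpha$. Thus each leak of $\U\setminus\R_\alpha$ either is a leak of $\U$ or has the form $(v,\alpha)$, where $v$ lies in a class of $\R_\alpha$.

If each class of $\R_\alpha$ had at most two vertices movable to $\alpha$, then $\ell(\U\setminus\R_\alpha)\le\ell(\U)+2|\R_\alpha|$. So $\U\setminus\R_\alpha$ would satisfy \eqref{leak-bound}, contrary to the minimality of $\U$. Hence some color $\beta(\alpha)\in\R_\alpha$ has at least three vertices in its class that are movable to $\alpha$. By Claim~\ref{solo-claim}(b), these vertices are all adjacent to $y$. Therefore $e(y,\beta(\alpha))\ge2$.

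We show that the map $\alpha\mapsto\beta(\alpha)$ is injective. Assume that $\beta(\alpha)=\beta(\alpha')$ for distinct loose colors $\alpha$ and $\alpha'$. This color lies in $\R_\alpha$ and has an arc to $\alpha'$, so $\alpha'\in\R_\alpha$. By Claim~\ref{solo-claim}(a), every path from $\alpha'$ to a light color contains $\alpha$. So $\alpha'$ has greater depth than $\alpha$. By symmetry, $\alpha$ also has greater depth than $\alpha'$, a contradiction.

Now charge each crowded color to itself, and charge each loose color $\alpha$ to $\beta(\alpha)$. Each color $\beta\in\U$ is charged at most once in each way. The first kind of charge requires $e(y,\beta)\ge1$, and the second requires $e(y,\beta)\ge2$. So $\beta$ is charged at most $e(y,\beta)$ times, and the claim follows.
\end{proof}

Let $t:=\max\{u-1,p/2\}$. For each $y\in P$, let $\sigma(y)$ be the total weight of the edges from $y$ to $F$.

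\begin{claim}
\label{balance-claim}
Each $y\in P$ satisfies $e_\U(y)+t\sigma(y)\ge tu/p$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{balance-claim}]
Write $e':=e_\U(y)$ and $s:=u-e'$. First suppose that $s\le1$. Now $u\le e'+1\le p$. Since $u\ge2$, we get
\[
\frac{tu}p=\max\left\{\frac{(u-1)u}p,\ \frac u2\right\}\le u-1\le e',
\]
as desired.

So assume that $s\ge2$. By Claim~\ref{fixed-claim} and Lemma~\ref{weight-lem}(a), and since $e(y)\ge e'$, we have $\sigma(y)\ge s/p+(s-2)e'/p^2$. Substituting $u=s+e'$ gives
\[
e'+t\sigma(y)-\frac{tu}p\ \ge\ \frac{e'}p\left(p-t+\frac{t(s-2)}p\right).
\]
If $t\le p$, then the right side is nonnegative. If $t>p$, then $t=u-1$. Since $e'\le p-1$, this gives $s-2\ge u-1-p=t-p$. So $t(s-2)/p\ge t-p$, and again the right side is nonnegative.
\end{proof}

To finish, let $W:=V(G)\setminus U$; we count $E(U,W)$ in two ways. Note that $P\subseteq W$, that $|W|=(k-u)m+1$, and that $|U|\le um-1$. Each $v\in W$ has a neighbor in $V_\alpha$ for every $\alpha\in L(v)\cap\U$, unless $(v,\alpha)$ is a leak. Each $y\in P$ is in no leak, and has exactly $|L(y)\cap\U|+e_\U(y)$ neighbors in $U$. Thus
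\begin{equation}
\label{lower}
|E(U,W)|\ge u\bigl((k-u)m+1\bigr)-\ell(\U)+\sum_{y\in P}e_\U(y).
\end{equation}

Each $v\in F$ has a neighbor in the class of every color of $L(v)\cap\U$ other than its own. So $v$ has at least $u-1$ neighbors in $U$, and hence at most $k-u$ in $W$. Every other vertex of $U$ has at most $k-1\le k-u+t$ neighbors in $W$. Thus
\begin{equation}
\label{upper}
|E(U,W)|\le(k-u+t)(um-1)-t|F|.
\end{equation}
Combining \eqref{lower} and \eqref{upper} gives
\[
\sum_{y\in P}e_\U(y)+t|F|\le tum-k-t+\ell(\U).
\]
Each vertex of $F$ is incident to total weight at most 1, so $|F|\ge\sum_{y\in P}\sigma(y)$. By Claim~\ref{balance-claim}, the left side above is at least $(pm+1)tu/p$, which exceeds $tum$. Therefore
\[
\ell(\U)>k+t=a+b+t\ge a+\frac{3p}2.
\]
However, \eqref{leak-bound} gives $\ell(\U)\le2(a-u)\le2a-4$. So $a>\frac{3p}2+4$, contrary to the assumption of this case.
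\end{proof}

{\footnotesize
\begin{thebibliography}{99}

\bibitem{Birken}
M.~Birken.
\newblock A Hajnal--Szemer\'edi theorem for skewed colorings.
\newblock arXiv:2609.18629, 2026.

\bibitem{CM}
D.~W. Cranston and R.~Mahmoud.
\newblock Equitable coloring in 1-planar graphs.
\newblock arXiv preprint, November 2023.

\bibitem{DeBiasio}
L.~DeBiasio.
\newblock A shortcut to the Hajnal--Szemer\'edi theorem.
\newblock arXiv:2612.15724, 2026.

\bibitem{Gao-Shan}
Y.~Gao and S.~Shan.
\newblock Equitable tree coloring of graphs II.
\newblock arXiv:2612.01948, 2026.

\bibitem{HS}
A.~Hajnal and E.~Szemer\'edi.
\newblock Proof of a conjecture of P.~Erd\H{o}s.
\newblock In {\em Combinatorial Theory and Its Applications, II (Balatonf\"ured, 1969)}, pages 601--623. North-Holland, 1970.

\bibitem{Haxell}
P.~E. Haxell.
\newblock A condition for matchability in hypergraphs.
\newblock {\em Graphs Combin.}, 11:245--248, 1995.

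\bibitem{KK-short}
H.~A. Kierstead and A.~V. Kostochka.
\newblock A short proof of the Hajnal--Szemer\'edi theorem on equitable colouring.
\newblock {\em Combin. Probab. Comput.}, 17:265--270, 2008.

\bibitem{KK-list}
H.~A. Kierstead and A.~V. Kostochka.
\newblock Equitable list coloring of graphs with bounded degree.
\newblock {\em J. Graph Theory}, 74(3):309--334, 2013.

\bibitem{KKMS}
H.~A. Kierstead, A.~V. Kostochka, M.~Mydlarz, and E.~Szemer\'edi.
\newblock A fast algorithm for equitable coloring.
\newblock {\em Combinatorica}, 30:217--224, 2010.

\bibitem{KKX-planar}
H.~A. Kierstead, A.~Kostochka, and Z.~Xiang.
\newblock Equitable list coloring of planar graphs with given maximum degree.
\newblock {\em J. Graph Theory}, 108(4):832--838, 2025.

\bibitem{KKX-survey}
H.~A. Kierstead, A.~Kostochka, and Z.~Xiang.
\newblock Results and problems on equitable coloring of graphs.
\newblock arXiv:2504.14711, 2025.

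\bibitem{KLX}
A.~Kostochka, D.~Lin, and Z.~Xiang.
\newblock Equitable coloring of planar graphs with maximum degree at least 8.
\newblock arXiv:2305.12041, 2023.

\bibitem{KPW}
A.~V. Kostochka, M.~J. Pelsmajer, and D.~B. West.
\newblock A list analogue of equitable coloring.
\newblock {\em J. Graph Theory}, 44(3):166--177, 2003.

\bibitem{Niu-Zhang}
B.~Niu and X.~Zhang.
\newblock A proof of the equitable vertex arboricity conjecture.
\newblock arXiv:2611.40441, 2026.

\bibitem{Pelsmajer}
M.~J. Pelsmajer.
\newblock Equitable list-coloring for graphs of maximum degree 3.
\newblock {\em J. Graph Theory}, 47:1--8, 2004.

\bibitem{Wang-Lih}
W.-F. Wang and K.-W. Lih.
\newblock Equitable list coloring of graphs.
\newblock {\em Taiwanese J. Math.}, 8:747--759, 2004.

\end{thebibliography}
}

\end{document}
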